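\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\veps}{\varepsilon}
\newcommand{\Pin}{\mathrm{Pin}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\st}{st}

\title{Stabilization numbers of closed four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
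We prove that every nonnegative integer is the least number of stabilizations by $S^2\times S^2$ needed to make some pair of homeomorphic closed smooth four-manifolds diffeomorphic. These manifolds are non-orientable. We also construct stably diffeomorphic closed orientable four-manifolds with equal Euler characteristics which need arbitrarily many stabilizations to become homotopy equivalent, and we prove the analogous result for finite two-complexes. The obstruction is an unstable vector bundle, carried by the second homology over a family of characters of the fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $S=S^2\times S^2$. A \emph{stabilization} of a 4-manifold is its connected sum with $S$. In 1964 Wall \cite{Wall} proved that homotopy equivalent, closed, simply connected smooth 4-manifolds become diffeomorphic after finitely many stabilizations. Gompf \cite{Gompf} obtained the same conclusion for any two homeomorphic, compact, orientable smooth 4-manifolds. Neither argument bounds the \emph{stabilization number}
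\[
\st(X_0,X_1)=\min\{n\ge 0 : X_0\# nS \text{ is diffeomorphic to } X_1\# nS\}\in \Z_{\ge 0}\cup\{\infty\},
\]
and it is a long-standing question whether one stabilization is always enough.

The usual gauge-theoretic invariants vanish after a stabilization, so lower bounds are hard to obtain. Hendricks, Hom, Stoffregen and Zemke \cite{HHSZ} constructed well-defined cobordism maps on involutive Heegaard Floer homology, and showed that the map for $S$ is nonzero. Kang \cite{Kang} used this to find homeomorphic contractible 4-manifolds with boundary for which $\st\ge 2$. Earlier, J.~Lin \cite{Lin} had found an exotic diffeomorphism which survives one stabilization. Involutive invariants of closed 4-manifolds were recently defined by Brass \cite{Brass}.

Non-orientable manifolds can have $\st=\infty$, as Cappell and Shaneson \cite{CappellShaneson} discovered. Kreck \cite{Kreck84} gave the simple example of $\RP^4\# K3$ and $\RP^4\# 11S$; see \cite{KP} for a systematic study. To our knowledge, the only values of $\st$ which have been established for homeomorphic closed 4-manifolds are $0$, $1$ and $\infty$.

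In this paper we show that every value occurs.

\begin{thm}\label{thm:main}
For every $n\ge 0$ there is a closed, connected, non-orientable smooth 4-manifold $N$ such that $N\# K3$ and $N\# 11S$ are homeomorphic and
\[
\st(N\# K3,\, N\# 11S)=n.
\]
In particular, no fixed number of stabilizations is enough for closed 4-manifolds which are homeomorphic and stably diffeomorphic.
\end{thm}

\subsection{Orientable manifolds and 2-complexes}

The same question makes sense for manifolds which are not assumed to be homeomorphic. Kreck and Schafer \cite{KreckSchafer} found stably diffeomorphic closed 4-manifolds with equal Euler characteristics which are not homotopy equivalent; see also \cite{HN}. In the other direction, Hambleton and Kreck \cite{HK} proved that such a pair becomes homeomorphic after one stabilization if the manifolds are orientable with finite fundamental group. Crowley and Sixt \cite{CrowleySixt} gave a bound in terms of the Hirsch length for polycyclic-by-finite groups. We show that there is no bound in general, even up to homotopy.

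\begin{thm}\label{thm:orientable}
For every $n\ge 0$ there are closed, connected, smooth spin 4-manifolds $M_0$ and $M_1$ such that $\st(M_0,M_1)$ is finite, but $M_0\# nS$ and $M_1\# nS$ are not homotopy equivalent.
\end{thm}

There is a parallel problem for 2-complexes. By Tietze's theorem, two finite connected 2-complexes with the same fundamental group and Euler characteristic become homotopy equivalent after wedging with enough 2-spheres. Metzler \cite{Metzler} and Dunwoody \cite{Dunwoody} showed that a sphere may be needed. Nicholson \cite{Nicholson} showed that this can happen arbitrarily far above the minimal Euler characteristic. We know of no earlier example in which more than one sphere is needed.

\begin{thm}\label{thm:complexes}
For every $n\ge 0$ there are finite connected 2-complexes $K_0$ and $K_1$, with isomorphic fundamental groups and equal Euler characteristics, such that $K_0\vee nS^2$ and $K_1\vee nS^2$ are not homotopy equivalent.
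\end{thm}

\subsection{The spherical module}

The proofs use no Floer homology. Suppose that $z$ is a family of unitary characters of $\pi_1(X)$, parametrized by a sphere. From the twisted second homology of $X$ we remove the part which is detected by the group, together with the part which is Poincar\'e dual to it. What remains is a module $E(X,z)$ over the continuous functions on the sphere. In our examples it is a vector bundle of small rank, although the Betti numbers of $X$ are large. A stabilization adds a trivial bundle of rank two.

For each prime $p$, there is a stably trivial bundle of rank two over $S^{2p+1}$ which stays nontrivial until its rank exceeds $p$. We construct a group with an involution $\varphi$, and a presentation of it, for which this bundle appears at a family $z$ while the trivial bundle appears at $z\circ\varphi$. Hence $\varphi$ cannot be realized by a homotopy equivalence until about $p/2$ stabilizations have been made. To prove Theorem~\ref{thm:main}, we use $\Pin^+$ bordism to arrange that $N\# K3$ and $N\# 11S$ are stably diffeomorphic, but only by maps which act on first homology as $\varphi$ does.

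Several ingredients have precedents. Comparing a 2-complex with its group in degree two, and passing to the boundary of a thickening, is the idea behind the bias invariants of \cite{Metzler, KreckSchafer, HN}. Lustig \cite{Lustig} related Nielsen classes of generating sets to 2-complexes by Fox calculus, and Evans \cite{Evans} distinguished Nielsen classes by unstable linear algebra. Presentations which express each of two generating sets in terms of the other were studied by Kapovich and Weidmann \cite{KW}. Padding relators by small cancellation words is due to Rips \cite{Rips}. Rank two bundles built from torsion in $\pi_*(S^3)$ appear in work of Rees \cite{Rees}.

\subsection{The role of orientations}

We do not settle Wall's question for homeomorphic closed \emph{orientable} 4-manifolds, and in particular the simply connected case remains open. The manifolds of Theorem~\ref{thm:orientable} are not homeomorphic. The only smooth input to Theorem~\ref{thm:main} is that $K3$ is nonzero in $\Pin^+$ bordism, and Gompf's theorem shows that this has no orientable analog. For the same reason, Theorem~\ref{thm:main} is specific to stabilization by $S^2\times S^2$; see Remark~\ref{rem:limits}.

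\subsection{Organization}

Section~\ref{sec:algebra} describes the vector bundles we use and fixes conventions for twisted homology. In Section~\ref{sec:spherical} we define the module $E(X,z)$. In Section~\ref{sec:marking} we introduce an operation which leaves this module unchanged and restricts the automorphisms of the fundamental group. In Section~\ref{sec:presentation} we construct the asymmetric presentation, and in Section~\ref{sec:pin} we carry out the $\Pin^+$ computations. The three theorems are proven in Section~\ref{sec:proofs}.

\section{Algebraic preliminaries}\label{sec:algebra}

Throughout, $p\ge 5$ is a prime, which we will eventually take to be large. We write $R$ for the ring of continuous functions $S^{2p+1}\to\C$, and $U(R)$ for the group of functions of absolute value one. The conjugate transpose of a matrix $\alpha$ over $R$ is denoted $\alpha^*$.

\subsection{Stably free modules}

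Recall that taking sections identifies complex vector bundles over $S^{2p+1}$ with finitely generated projective $R$-modules.

\begin{lem}\label{lem:bundle}
There are an integer $s\ge 2$ and an $s\times s$ matrix $\alpha$ over $R$ such that $\alpha\alpha^*$ and $\alpha^*\alpha$ are idempotent, and the following hold.
\begin{enumerate}
\item The module $\im(1-\alpha^*\alpha)$ is isomorphic to $R^2$.
\item Let $P=\im(1-\alpha\alpha^*)$. Then $P\oplus R^j$ is not free if $j+2\le p$, and $P\oplus P\oplus R^j$ is not free if $j+4\le p$.
\end{enumerate}
\end{lem}

\begin{proof}
We use two results of Serre \cite{Serre}. The group $\pi_{2p}(S^3)$ contains an element $a$ of order $p$, and $\pi_i(S^{2k+1})$ is finite of order prime to $p$ whenever $2k+1<i<2k+2p-2$. View $a$ as an element of $\pi_{2p}(U(2))$. For $2\le k\le p-1$, the first group in the exact sequence
\[
\pi_{2p+1}(S^{2k+1})\to \pi_{2p}(U(k))\to\pi_{2p}(U(k+1))
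\]
is finite of order prime to $p$. Hence the image of $a$ in $\pi_{2p}(U(k))$ has order $p$ for $2\le k\le p$.

Let $\xi$ be the rank two bundle over $S^{2p+1}$ with clutching class $a$. The clutching classes of $\xi\oplus\C^j$ and $\xi\oplus\xi\oplus\C^j$ are the images of $a$ and $2a$. These bundles are therefore nontrivial as long as their ranks are at most $p$.

On the other hand $\pi_{2p}(U)=0$, so there is a unitary isomorphism $\C^{s-2}\oplus\xi\cong\C^s$ for some $s$. Let the first $s-2$ columns of $\alpha$ be the images of the standard frame of $\C^{s-2}$, and let the last two columns be zero. Then $1-\alpha^*\alpha$ is the projection onto the last two coordinates, and $1-\alpha\alpha^*$ is the orthogonal projection onto $\xi$.
\end{proof}

We fix $s$, $\alpha$ and $P$ from now on.

\begin{lem}\label{lem:unitaries}
Given $f,g\in R$, there are finitely many pairs $(u_k,v_k)$ of elements of $U(R)$ such that $f=\sum_k u_k$ and $g=\sum_k v_k$.
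\end{lem}

\begin{proof}
View $(f,g)$ as one function on two disjoint spheres. It is a finite sum of functions of the form $h$ or $ih$, where $h$ is real and $|h|\le 2$. Such an $h$ equals $u+\bar u$, where $u=h/2+i\sqrt{1-h^2/4}$.
\end{proof}

\subsection{Twisted coefficients}

Let $X$ be a connected CW complex with fundamental group $\pi$. A \emph{family of characters} is a homomorphism $z\colon\pi\to U(R)$. It factors through $H_1(X;\Z)$, so basepoints play no role. We set
\[
C_*(X;z)=R\otimes_{\Z\pi}C_*(\widetilde X)\quad\text{and}\quad C^*(X;z)=\Hom_{\Z\pi}(C_*(\widetilde X),R),
\]
where $g\in\pi$ acts on $R$ by $z(g)$ in the first formula and by $z(g)^{-1}$ in the second. These compute the homology and cohomology of the same local system. If $X$ is the complex of a finite presentation, the boundary of the 2-cell $r$ is given by Fox derivatives,
\[
\partial r=\sum_x z\left(\frac{\partial r}{\partial x}\right)x,
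\]
and the coboundary $C^1\to C^2$ is the conjugate transpose of this map. We use the same notation for homology twisted by a homomorphism $\lambda\colon\pi\to\C^\times$.

If $X$ is a closed 4-manifold with orientation character $w\colon\pi\to\{\pm1\}$, then Poincar\'e duality takes the form $H^k(X;zw)\cong H_{4-k}(X;z)$.

\section{The spherical module}\label{sec:spherical}

In this section we define our obstruction, and compute it for the boundary of a thickened 2-complex.

\subsection{The construction}

Let $X$ be a closed connected 4-manifold with fundamental group $\pi$, let $c\colon X\to B\pi$ be the classifying map, and let $z$ be a family of characters. Consider the maps
\begin{equation}\label{eq:three-term}
H^2(\pi;zw)\xrightarrow{\ i_X\ }H_2(X;z)\xrightarrow{\ c_*\ }H_2(\pi;z),
\end{equation}
where $i_X$ is $c^*$ followed by Poincar\'e duality.

\begin{define}
The \emph{spherical module} of $(X,z)$ is the $R$-module
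\[
E(X,z)=\ker c_*\big/(\ker c_*\cap\im i_X).
\]
\end{define}

\begin{lem}\label{lem:basic}\leavevmode
\begin{enumerate}
\item A homotopy equivalence $f\colon X\to X'$ induces an isomorphism $E(X,z\circ f_*)\cong E(X',z)$.
\item $E(X\# X',z)\cong E(X,z|_{\pi_1X})\oplus E(X',z|_{\pi_1X'})$.
\item If $z$ is trivial, then $E(X,z)$ is free of rank at most $b_2(X)$. Equality holds if $X$ is simply connected.
\end{enumerate}
\end{lem}

\begin{proof}
A homotopy equivalence preserves $w$, and preserves the twisted fundamental class up to sign. It therefore induces an isomorphism of the sequences \eqref{eq:three-term}, up to the sign of $i_X$. This proves (1).

For (2), note that $S^3$ has no homology or cohomology in degrees one and two, and that the classifying space of a free product is a wedge. By Mayer--Vietoris, the sequence \eqref{eq:three-term} for $X\# X'$ is the direct sum of the sequences for $X$ and $X'$.

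If $z$ is trivial, then \eqref{eq:three-term} is obtained from the corresponding sequence of finite-dimensional complex vector spaces by tensoring with $R$. This proves (3).
\end{proof}

\subsection{Thickened 2-complexes}

Let $K$ be the complex of a finite presentation of a group $\pi$. We define
\[
\Sigma(K,z)=\ker\big(H_2(K;z)\to H_2(\pi;z)\big),\qquad
\Sigma^*(K,z)=\coker\big(H^2(\pi;z)\to H^2(K;z)\big).
\]
The first module is a homotopy invariant of $(K,z)$, and wedging with a 2-sphere adds a copy of $R$ to it.

Let $W$ be a spin 5-dimensional handlebody with one handle for each cell of $K$, so that $W\simeq K$, and write $M(K)=\partial W$. Since $W$ is obtained from its boundary by attaching handles of index at least three, we have $\pi_1M(K)=\pi$.

\begin{lem}\label{lem:double}
There is an exact sequence
\[
0\to\Sigma^*(K,z)\to E(M(K),z)\to\Sigma(K,z)\to 0.
\]
\end{lem}

\begin{proof}
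Write $M=M(K)$. We have $H_3(W;z)=0$, and duality gives $H_2(W,M;z)\cong H^3(K;z)=0$ and $H_3(W,M;z)\cong H^2(K;z)$. The sequence of the pair $(W,M)$ thus becomes
\[
0\to H^2(K;z)\to H_2(M;z)\to H_2(K;z)\to 0.
\]
Up to sign, the first map is restriction to $M$ followed by Poincar\'e duality. Hence $\im i_M$ is the image of $H^2(\pi;z)$ in the submodule $H^2(K;z)$. Since $c$ extends over $W$, the kernel of $c_*$ is the preimage of $\Sigma(K,z)$. The claim follows.
\end{proof}

\section{Marking elements of the fundamental group}\label{sec:marking}

To use Lemma~\ref{lem:basic} we must know how a homotopy equivalence acts on characters. In this section we describe a way of enlarging the fundamental group which gives this control.

\subsection{The construction}

Let $\pi$ be a finitely presented group, let $g\in\pi$ have infinite order, and let $q$ be a positive integer.

\begin{define}
The result of \emph{marking $g$ with weight $q$} is the group
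\[
\pi'=\langle\,\pi,x\mid gx^qg^{-1}x^{-q-1}\,\rangle .
\]
To mark $g$ in a presentation complex $K$ for $\pi$, we attach the corresponding 1-cell and 2-cell. To mark $g$ in a closed 4-manifold $X$ with fundamental group $\pi$, we attach an orientable 1-handle and the corresponding 2-handle to $X\times[0,1]$. This gives a cobordism $V$ from $X$ to the marked manifold $X'$.
\end{define}

The relator preserves orientation, so the 2-handle can be attached. Either framing is allowed for now. Since $V$ is obtained from $X'$ by attaching a 3-handle and a 4-handle, we have $\pi_1X'=\pi_1V=\pi'$.

The relator abelianizes to $-x$, so $H_1(\pi';\Z)=H_1(\pi;\Z)$. We use this to identify characters of $\pi$ with characters of $\pi'$; they all take the value $1$ on $x$. For any such character $z$, the Fox derivatives of the new relator $r$ are
\begin{equation}\label{eq:fox-mark}
z\left(\frac{\partial r}{\partial x}\right)=q\,z(g)-(q+1),\qquad
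z\left(\frac{\partial r}{\partial y}\right)=0\quad\text{for each generator $y$ of $\pi$}.
\end{equation}

\subsection{Invariance of the spherical module}

\begin{lem}\label{lem:mark-invariance}
Suppose that $K'$ and $X'$ are obtained from $K$ and $X$ by marking. For every family of characters $z$, we have $\Sigma(K',z)\cong\Sigma(K,z)$ and $E(X',z)\cong E(X,z)$.
\end{lem}

\begin{proof}
The group $\pi'$ is the amalgam of $\pi$ and a Baumslag--Solitar group along the infinite cyclic group $\langle g\rangle$. The standard presentation of a Baumslag--Solitar group is aspherical. Hence $B\pi'$ is obtained from $B\pi$ by attaching the 1-cell $x$ and the 2-cell $r$.

The relative chain complex of each of the pairs $(K',K)$, $(B\pi',B\pi)$ and $(V,X)$ is therefore the map $R\to R$ given by $q\,z(g)-(q+1)$. This function vanishes nowhere, since $|z(g)|=1$. So all three pairs have vanishing homology and cohomology for every family of characters. The claim about $\Sigma$ follows.

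Applying this to $zw$ and using duality, we see that $(V,X')$ also has vanishing homology. Thus $H_2(X;z)$ and $H_2(X';z)$ are both identified with $H_2(V;z)$, compatibly with the maps to $H_2(\pi';z)\cong H_2(\pi;z)$. The twisted fundamental classes of $X$ and $X'$ are homologous in $V$. Hence the maps $i_X$ and $i_{X'}$ also agree under the identification $H^2(\pi';zw)\cong H^2(\pi;zw)$.
\end{proof}

\subsection{Rigidity}

\begin{prop}\label{prop:rigidity}
Let $\pi$ be a finitely presented group and write $A=H_1(\pi;\Z)$. Let $O_1,\dots,O_k$ be finite subsets of $\pi$. Suppose that for each $j$, the elements of $O_j$ have primitive and pairwise distinct images in $A/\mathrm{torsion}$. Then there are weights $q_1,\dots,q_k$ with the following property. If $\Gamma$ is obtained by marking each element of $O_j$ with weight $q_j$, for all $j$, then every automorphism of $\Gamma$ preserves the image of each $O_j$ in $A=H_1(\Gamma;\Z)$.
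\end{prop}

\begin{proof}
Let $T=\Hom(A,\C^\times)$. This is a disjoint union of complex tori, one for each character of the torsion subgroup of $A$. The function $h_\pi(\lambda)=\dim H_1(\pi;\lambda)$ is upper semicontinuous on $T$ in the Zariski topology. Call an irreducible hypersurface $D\subset T$ a \emph{jump divisor} of $\pi$ if the generic value of $h_\pi$ on $D$ exceeds its generic value on the component of $T$ containing $D$. There are finitely many jump divisors.

For $a\in A$ which is primitive modulo torsion, and a real number $\rho>1$, set
\[
D(a,\rho)=\{\lambda\in T:\lambda(a)=\rho\}.
\]
Since $a$ generates a direct summand of $A$, this set meets each component of $T$ in an irreducible hypersurface. Any one of these hypersurfaces $D$ determines $\rho$, and determines $a$ modulo torsion. Indeed, $|\lambda(b)|$ is constant for $\lambda\in D$ exactly when $b\equiv ma$ modulo torsion for some $m\in\Z$, and the constant is then $\rho^m$. We say that $D$ has \emph{height} $\rho$.

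Choose the $q_j$ so that the numbers $\rho_j=(q_j+1)/q_j$ are distinct, and none of them is the height of a jump divisor of $\pi$. By \eqref{eq:fox-mark},
\[
h_\Gamma(\lambda)=h_\pi(\lambda)+\#\{(j,g): g\in O_j,\ \lambda(g)=\rho_j\}.
\]
Hence the jump divisors of $\Gamma$ of height $\rho_j$ are precisely the components of the sets $D([g],\rho_j)$ with $g\in O_j$.

Let $\theta$ be the automorphism of $A$ induced by an automorphism of $\Gamma$. The map $\lambda\mapsto\lambda\circ\theta^{-1}$ preserves $h_\Gamma$, and it sends $D(a,\rho)$ to $D(\theta a,\rho)$. So for $g\in O_j$, each component of $D(\theta[g],\rho_j)$ is a component of $D([g'],\rho_j)$ for some $g'\in O_j$. We must have $[g']\equiv\theta[g]$ modulo torsion, so $g'$ does not depend on the component. It follows that the torsion class $\theta[g]-[g']$ is killed by a character in every component of $T$. This class is therefore zero.
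\end{proof}

\section{An asymmetric presentation}\label{sec:presentation}

The purpose of this section is to prove the following.

\begin{prop}\label{prop:asymmetric}
There are a finite presentation complex $K$, an involution $\varphi$ of $G=\pi_1K$, and a family of characters $z$ of $G$, such that
\[
\Sigma(K,z)\cong\Sigma^*(K,z)\cong P\quad\text{and}\quad
\Sigma(K,z\circ\varphi)\cong\Sigma^*(K,z\circ\varphi)\cong R^2.
\]
\end{prop}

Since $P$ and $R^2$ are projective, the sequence in Lemma~\ref{lem:double} splits, and we obtain:

\begin{cor}\label{cor:asymmetric}
$E(M(K),z)\cong P\oplus P$ and $E(M(K),z\circ\varphi)\cong R^4$.
\end{cor}

\subsection{A group with two generating sets}

Apply Lemma~\ref{lem:unitaries} to each pair of corresponding entries of $\alpha$ and $\alpha^*$. We obtain $u_1,\dots,u_m,v_1,\dots,v_m\in U(R)$ and disjoint subsets $I_{ij}\subset\{1,\dots,m\}$, for $1\le i,j\le s$, such that
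\begin{equation}\label{eq:entries}
\alpha_{ji}=\sum_{k\in I_{ij}}u_k\quad\text{and}\quad(\alpha^*)_{ji}=\sum_{k\in I_{ij}}v_k.
\end{equation}

Consider the free group on letters $c_k,c_k'$ for $1\le k\le m$ and $e_i,e_i'$ for $1\le i\le s$. Let $\varphi$ exchange each primed letter with the corresponding unprimed letter. For a large integer $J$, set
\[
r_i=(e_i')^{-1}\cdot\prod_{j=1}^s\prod_{k\in I_{ij}}c_ke_jc_k^{-1}\cdot\prod_{\ell=iJ+1}^{(i+1)J}e_1^{\ell}e_2^{\ell}e_1^{-\ell}e_2^{-\ell}
\quad\text{and}\quad r_i'=\varphi(r_i).
\]
Let $L$ be the complex of the presentation with relators $r_1,r_1',\dots,r_s,r_s'$, and let $H=\pi_1L$. Then $\varphi$ induces an involution of $H$.

\begin{lem}\label{lem:aspherical}
If $J$ is sufficiently large, then $L$ is aspherical.
\end{lem}

\begin{proof}
The relators are cyclically reduced and have length at least $4J^2$. They are not proper powers, since $e_i'$ occurs exactly once in $r_i$.

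Call the factors $e_1^{\ell}e_2^{\ell}e_1^{-\ell}e_2^{-\ell}$, their images under $\varphi$, and the inverses of these words \emph{blocks}. A block together with its two neighboring letters occurs in exactly one position among all the cyclic words $r_i^{\pm1}$ and $(r_i')^{\pm1}$. Hence a piece meets at most two blocks, and has length at most $8(s+1)J+C$, where $C$ does not depend on $J$. For large $J$ the presentation therefore satisfies $C'(1/6)$, and no relator is conjugate to another relator or to its inverse. The complex of such a presentation is aspherical \cite{LS, CCH}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:asymmetric}}

Let $\Lambda\subset L$ be the wedge of the circles $c_k$, $c_k'$ and $e_i$. We omit the circles $e_i'$, and this is the only asymmetry in the construction. The relator $r_i$ expresses $e_i'$ in terms of the remaining letters, so $\pi_1\Lambda\to H$ is surjective. Define
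\[
K=(L\times\{\mathrm{pt}\})\cup(\Lambda\times S^1)\subset L\times S^1.
\]
This is a presentation complex for $G=H\times\Z$. By Lemma~\ref{lem:aspherical}, we may take $BG=L\times S^1$.

Extend $\varphi$ by the identity on $\Z$. Define $z$ to be trivial on $\Z$, and set
\[
z(c_k)=u_k,\qquad z(c_k')=v_k,\qquad z(e_i)=z(e_i')=1.
\]
Every relator maps to $1$, so $z$ is well-defined.

We first compute $\partial\colon C_2(L;z)\to C_1(L;z)$. The word $c_ke_jc_k^{-1}$ contributes $u_ke_j$, and its image under $\varphi$ contributes $v_ke_j'$. The blocks contribute zero. By \eqref{eq:entries},
\[
\partial r_i=-e_i'+\sum_j\alpha_{ji}e_j\quad\text{and}\quad
\partial r_i'=-e_i+\sum_j(\alpha^*)_{ji}e_j'.
\]
Write $(\mathbf{x},\mathbf{y})\in R^s\oplus R^s$ for the coefficients of the cells $r_i$ and $r_i'$ in a 2-chain. Its boundary has no components along the $c_k$ or $c_k'$, and its components along the $e_i$ and $e_i'$ are
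\begin{equation}\label{eq:boundary}
(\alpha\mathbf{x}-\mathbf{y},\ \alpha^*\mathbf{y}-\mathbf{x}).
\end{equation}

Since $z$ is trivial on the circle factor, the inclusion $K\to BG$ induces the evident inclusion of chain complexes
\[
C_*(L;z)\oplus C_{*-1}(\Lambda;z)\to C_*(L;z)\oplus C_{*-1}(L;z).
\]
Hence
\[
\Sigma(K,z)\cong\ker\big(H_1(\Lambda;z)\to H_1(L;z)\big),\qquad
\Sigma^*(K,z)\cong\coker\big(H^1(L;z)\to H^1(\Lambda;z)\big).
\]

The kernel consists of the boundaries in $L$ which are supported in $\Lambda$. The chain \eqref{eq:boundary} has this property exactly when $\mathbf{x}=\alpha^*\mathbf{y}$, and it then equals $(\alpha\alpha^*-1)\mathbf{y}$. So $\Sigma(K,z)\cong P$.

The cokernel is the quotient of $C^1(\Lambda;z)$ by the restrictions of cocycles on $L$. Let $\mathbf{f},\mathbf{f}'\in R^s$ be the values of a cochain on the $e_i$ and the $e_i'$. Taking the conjugate transpose of \eqref{eq:boundary}, the cochain is a cocycle exactly when $\mathbf{f}'=\alpha^*\mathbf{f}$ and $\mathbf{f}=\alpha\mathbf{f}'$. Its values on the $c_k$ and $c_k'$ are unconstrained. Thus a cochain on $\Lambda$ extends to a cocycle exactly when $\mathbf{f}=\alpha\alpha^*\mathbf{f}$, and
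\[
\Sigma^*(K,z)\cong R^s/\ker(1-\alpha\alpha^*)\cong P.
\]

Replacing $z$ by $z\circ\varphi$ exchanges $u_k$ with $v_k$, and hence exchanges $\alpha$ with $\alpha^*$. Both modules then become $\im(1-\alpha^*\alpha)\cong R^2$. \qed

\section{$\Pin^+$ structures}\label{sec:pin}

In this section we construct a non-orientable manifold $Q$ on which a connected sum with $K3$ has the same stable effect as an involution of the fundamental group.

\subsection{Background}

We use the following facts from \cite{KT}; see also \cite{Stolz}. If a manifold $X$ admits a $\Pin^+$ structure on its tangent bundle, then the set of such structures is a torsor over $H^1(X;\Z/2)$. An orientation-preserving loop in a $\Pin^+$ 4-manifold has a framing for which the structure extends over the trace of the surgery. There is an isomorphism
\[
\eta\colon\Omega_4^{\Pin^+}\to\Z/16
\]
which takes the values $1$ and $-1$ on the two $\Pin^+$ structures of $\RP^4$, and takes the value $8$ on $K3$.

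Given a group $\Gamma$ and a nontrivial homomorphism $w\colon\Gamma\to\Z/2$, let $B$ be the homotopy pullback of
\[
B\Pin^+\xrightarrow{\ w_1\ }B\Z/2\xleftarrow{\ w\ }B\Gamma,
\]
and let $\Omega_4(\Gamma,w)$ be the bordism group of 4-manifolds with a tangential $B$-structure. Up to homotopy, a $B$-structure on a connected manifold $X$ is specified by a $\Pin^+$ structure and a homomorphism $\pi_1X\to\Gamma$ which pulls back $w$ to $w_1(X)$. The homomorphism matters only up to conjugation by $\ker w$. If it is an isomorphism, then $X\to B$ is 2-connected, and the following case of Kreck's theorem applies.

\begin{thm}[{\cite[Theorem C]{Kreck99}}]\label{thm:kreck}
Let $X$ and $X'$ be closed connected smooth 4-manifolds with $B$-structures for which the homomorphisms to $\Gamma$ are isomorphisms. If $[X]=[X']$ in $\Omega_4(\Gamma,w)$, then $X\# kS$ is diffeomorphic to $X'\# k'S$ for some $k$ and $k'$. The same holds for spin manifolds and $\Omega_4^{\mathrm{Spin}}(B\Gamma)$.
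\end{thm}

We will also need a twisted version of $\eta$. Let $\frp$ be a $\Pin^+$ structure on a closed 4-manifold $X$, and let $\chi\in H^1(X;\Z/4)$. The 4-fold cover determined by $\chi$ factors as a composition of double covers $X_2\to X_1\to X$. Pull $\frp$ back to $X_1$, and change it by the class in $H^1(X_1;\Z/2)$ of the cover $X_2\to X_1$. We write $\eta_\chi(X,\frp)\in\Z/16$ for the value of $\eta$ on the result.

This is a bordism invariant of $(X,\frp,\chi)$. It is additive under disjoint unions, and hence under connected sums. We have
\begin{equation}\label{eq:eta-chi}
\eta_\chi=2\eta\quad\text{if }\chi=0,\qquad\qquad
\eta_\chi=-2\eta\quad\text{if $X=\RP^4$ and $\chi\neq0$}.
\end{equation}
In the second case $X_1$ consists of two copies of $\RP^4$, and the structure is changed on both.

\subsection{The manifold $Q$}

Begin with the connected sum of six copies of $\RP^4$, whose fundamental groups are generated by $a_1,\dots,a_6$. Give it the $\Pin^+$ structure whose summands have $\eta$-invariants
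\[
(\veps_1,\dots,\veps_6)=(1,-1,1,1,1,1).
\]
Take the connected sum with two copies of $S^1\times S^3$, with generators $y_1$ and $y_2$. Then perform surgery on five orientation-preserving loops representing
\[
a_3a_4,\qquad a_3a_5,\qquad a_3a_6,\qquad y_1^{-2}a_1a_3,\qquad y_2^{-2}a_2a_3,
\]
framed so that the $\Pin^+$ structure extends. Call the result $Q$. Each surgery increases $b_2$ by at most two, so $b_2(Q)\le10$. We have
\[
\pi_1Q=\langle\,a_1,a_2,a_3,y_1,y_2\mid a_1^2=a_2^2=a_3^2=1,\ y_1^2=a_1a_3,\ y_2^2=a_2a_3\,\rangle.
\]
Let $\varphi$ be the involution which exchanges $a_1$ with $a_2$, exchanges $y_1$ with $y_2$, and fixes $a_3$. Let $\chi\colon\pi_1Q\to\Z/4$ be given by $\chi(y_1)=1$ and $\chi(a_1)=2$, and by zero on the other generators.

For the rest of this section, $N$ denotes any manifold obtained from $Q$ by a cobordism of 1-handles and 2-handles over which the $\Pin^+$ structure extends. We write $\Gamma=\pi_1N$ and $w=w_1(N)$. The fundamental group of the cobordism is $\Gamma$, and we write $a_i$ also for the image of $a_i$ in $\Gamma$.

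\begin{lem}\label{lem:bordism}
For each $\Pin^+$ structure $\frp$ on $N$ there is a sign $\veps(\frp)=\pm1$ such that $(N,\frp)$ is bordant over $B\Gamma$ to six disjoint copies of $\RP^4$, where the $i$-th copy maps to $B\Gamma$ by $a_i$ and has $\eta=\veps(\frp)\veps_i$. Both signs occur.
\end{lem}

\begin{proof}
Let $V$ be the full cobordism of 1-handles and 2-handles from $\#^6\RP^4$ to $N$. It carries a $\Pin^+$ structure $\frp_0$ by construction. Since $V$ is obtained from $N$ by attaching 3-handles and 4-handles, $\pi_1V=\Gamma$. Hence every $\Pin^+$ structure on $N$ is the restriction of $\frp_0+\xi$ for some $\xi\colon\Gamma\to\Z/2$.

The five relators above show that $\xi$ takes the same value on all of the $a_i$. So adding $\xi$ changes the structure either on all six summands or on none of them. Both cases occur, as we may take $\xi=w$ or $\xi=0$. Finally, a connected sum is bordant to the disjoint union of its summands.
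\end{proof}

\subsection{Connected sum with $K3$}

We identify the fundamental groups of $N\# K3\# nS$ and $N\#(n+11)S$ with $\Gamma$ in the obvious way.

\begin{prop}\label{prop:obstruction}
Suppose that $\chi$ extends to a homomorphism $\chi\colon\Gamma\to\Z/4$. Then for every $n\ge0$, there is no diffeomorphism $N\# K3\# nS\to N\#(n+11)S$ which pulls back $\chi$ to $\chi$.
\end{prop}

\begin{proof}
Let $\frp$ be a $\Pin^+$ structure on $N$, and write $\veps=\veps(\frp)$. By Lemma~\ref{lem:bordism} and \eqref{eq:eta-chi},
\[
\eta(N,\frp)=\veps(1-1+4)=4\veps\quad\text{and}\quad\eta_\chi(N,\frp)=2\veps(-1-1+4)=4\veps.
\]
A connected sum with $S$ or $K3$ does not change the set of $\Pin^+$ structures. A copy of $S$ contributes zero to both invariants. A copy of $K3$ contributes $8$ to $\eta$ and $16=0$ to $\eta_\chi$. Hence $\eta-\eta_\chi=0$ for every $\Pin^+$ structure on $N\#(n+11)S$, while $\eta-\eta_\chi=8$ for every $\Pin^+$ structure on $N\# K3\# nS$.
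\end{proof}

\begin{prop}\label{prop:stable}
Suppose that $\Gamma$ has an automorphism $\varphi$ which preserves $w$, exchanges $a_1$ with $a_2$, and fixes $a_3$. Then $\st(N\# K3,\,N\# 11S)$ is finite.
\end{prop}

\begin{proof}
Each $a_i$ gives a splitting of $w$, and hence a homomorphism
\[
\Z/16\cong\Omega_4^{\Pin^+}=\Omega_4(\Z/2,\mathrm{id})\to\Omega_4(\Gamma,w).
\]
Let $A_i$ be the image of $1$. Since $a_i\notin\ker w$, every conjugate of $a_i$ is a conjugate by an element of $\ker w$. Thus $A_i$ depends only on the conjugacy class of $a_i$. We have $[K3]=8A_3=-8A_3$.

Choose $\Pin^+$ structures $\frp_\pm$ on $N$ with $\veps(\frp_\pm)=\pm1$. Equip $N$ first with $\frp_+$ and the identity map $\pi_1N\to\Gamma$, and then with $\frp_-$ and the map $\varphi$. By Lemma~\ref{lem:bordism}, the resulting classes are
\[
A_1-A_2+4A_3\quad\text{and}\quad-(A_2-A_1+4A_3).
\]
They differ by $8A_3=[K3]$. By Theorem~\ref{thm:kreck}, $N\# K3\# kS$ is diffeomorphic to $N\# k'S$ for some $k$ and $k'$. Comparing Euler characteristics gives $k'=k+11$.
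\end{proof}

\section{Completing the proofs}\label{sec:proofs}

Throughout this section, $K$, $G$, $\varphi$ and $z$ are as in Proposition~\ref{prop:asymmetric}.

\subsection{Exotic pairs}

Let
\[
N_0=Q\# M(K)\#(S^1\times S^3)\#(S^1\times S^3),
\]
and write $t$ and $t'$ for the generators coming from the last two summands. The involutions of $\pi_1Q$ and $G$, together with the exchange of $t$ and $t'$, define an involution $\varphi$ of $\pi_1N_0$. It preserves the orientation character. We extend $z$ and $\chi$ trivially over the other free factors.

Fix a finite generating set of $\pi_1Q*G$. Consider the subset $\{t,t'\}$ of $\pi_1N_0$, and for each generator $h$ consider the two subsets
\[
\{th,\ t'\varphi(h)\}\quad\text{and}\quad\{th^{-1},\ t'\varphi(h)^{-1}\}.
\]
These satisfy the hypothesis of Proposition~\ref{prop:rigidity}. Let $N$ be obtained from $N_0$ by marking them with the weights given there, using framings over which the $\Pin^+$ structure extends. Write $\Gamma=\pi_1N$.

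Since $M(K)$ bounds a spin handlebody with handles of index at most two, $N$ is obtained from $Q$ by a cobordism of the kind considered in Section~\ref{sec:pin}. The two elements of each marked subset are exchanged by $\varphi$ and have the same weight. Hence $\varphi$ extends to an involution of $\Gamma$ which permutes the new generators and preserves $w$.

\begin{lem}\label{lem:two-actions}
Every automorphism of $\Gamma$ acts on $H_1(\Gamma;\Z)$ either as the identity or as $\varphi$.
\end{lem}

\begin{proof}
Let $\theta$ be the induced map, and use additive notation. By Proposition~\ref{prop:rigidity}, $\theta$ preserves the image of each marked subset. After composing with $\varphi$, we may assume that $\theta$ fixes $t$ and $t'$.

Suppose that $\theta(t+h)=t'+\varphi(h)$ for some generator $h$. Then $\theta(t-h)=2t-t'-\varphi(h)$. The coefficient of $t'$ in this class is $-1$, so it is neither $t-h$ nor $t'-\varphi(h)$. This is a contradiction. Hence $\theta(t+h)=t+h$ for every $h$, and $\theta$ is the identity.
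\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first recall Kreck's argument \cite{Kreck84} that $N\# K3$ and $N\# 11S$ are homeomorphic. Let $Z$ be the closed simply connected topological 4-manifold with negative definite $E_8$ intersection form. By Freedman's classification \cite{Freedman}, $K3$ is homeomorphic to $Z\# Z\# 3S$, and $Z\#\overline Z$ is homeomorphic to $8S$. Since $N$ is non-orientable, $N\# Z$ is homeomorphic to $N\#\overline Z$. Combining these gives the homeomorphism.

By Proposition~\ref{prop:stable}, the number $d=\st(N\# K3,\,N\# 11S)$ is finite. Choose a diffeomorphism
\[
f\colon N\# K3\# dS\to N\#(d+11)S.
\]
By Proposition~\ref{prop:obstruction}, $f$ does not act as the identity on $H_1(\Gamma;\Z)$. By Lemma~\ref{lem:two-actions} it acts as $\varphi$, so $z\circ f_*=z\circ\varphi$. Lemma~\ref{lem:basic} now gives
\[
E(N\# K3\# dS,\,z\circ\varphi)\cong E(N\#(d+11)S,\,z).
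\]

Both families are trivial on every summand of $N_0$ other than $M(K)$. The spherical module of $Q$ for the trivial family is $R^e$ for some $e\le10$, and that of $S^1\times S^3$ is zero. By Lemmas~\ref{lem:basic} and~\ref{lem:mark-invariance} and Corollary~\ref{cor:asymmetric}, the isomorphism above reads
\[
R^4\oplus R^{e+22+2d}\cong P\oplus P\oplus R^{e+22+2d}.
\]
By Lemma~\ref{lem:bundle}, this forces $e+26+2d>p$. Hence $d>(p-36)/2$.

Given $n$, choose the prime $p$ so large that $d\ge n$. Replacing $N$ by $N\#(d-n)S$ gives a homeomorphic pair with stabilization number exactly $n$.
\end{proof}

\subsection{Orientable manifolds and 2-complexes}

Fix a finite generating set of $G$, and let $\pi=G*\langle t\rangle$. Extend $\varphi$ by $\varphi(t)=t$, and extend $z$ by $z(t)=1$. Apply Proposition~\ref{prop:rigidity} to the singletons $\{t\}$ and $\{th\}$, where $h$ ranges over the generators, and call the resulting weights $q$ and $q_h$.

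Let $\Gamma_0$ be obtained by marking $t$ with weight $q$ and each $th$ with weight $q_h$. Let $\Gamma_1$ be obtained by marking $t$ with weight $q$ and each $t\varphi(h)$ with weight $q_h$. Then $\varphi$ extends to an isomorphism $\Gamma_0\to\Gamma_1$. The marked classes generate $H_1(\pi;\Z)$, so every automorphism of $\Gamma_0$ acts trivially on first homology. It follows that
\begin{equation}\label{eq:forced}
\text{every isomorphism $\Gamma_0\to\Gamma_1$ pulls back $z$ to $z\circ\varphi$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:complexes}]
Let $K_0$ and $K_1$ be obtained from $K\vee S^1$ by the two sets of markings. They have isomorphic fundamental groups and the same number of cells in each dimension. Suppose that $K_0\vee nS^2\simeq K_1\vee nS^2$. By \eqref{eq:forced}, Lemma~\ref{lem:mark-invariance} and Proposition~\ref{prop:asymmetric},
\[
R^{2+n}\cong\Sigma(K_0\vee nS^2,\,z\circ\varphi)\cong\Sigma(K_1\vee nS^2,\,z)\cong P\oplus R^n.
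\]
This contradicts Lemma~\ref{lem:bundle} if we choose $p\ge n+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orientable}]
Let $M_0$ and $M_1$ be obtained from $M(K)\#(S^1\times S^3)$ by the two sets of markings, framed so that the spin structure extends. Each $M_i$ bounds a spin handlebody with fundamental group $\Gamma_i$, and so is zero in $\Omega_4^{\mathrm{Spin}}(B\Gamma_i)$. The groups are isomorphic and the Euler characteristics agree, so $\st(M_0,M_1)$ is finite by Theorem~\ref{thm:kreck}.

Suppose that $M_0\# nS\simeq M_1\# nS$. By \eqref{eq:forced}, Lemmas~\ref{lem:basic} and~\ref{lem:mark-invariance}, and Corollary~\ref{cor:asymmetric},
\[
R^{4+2n}\cong E(M_0\# nS,\,z\circ\varphi)\cong E(M_1\# nS,\,z)\cong P\oplus P\oplus R^{2n}.
\]
This contradicts Lemma~\ref{lem:bundle} if we choose $p\ge 2n+4$.
\end{proof}

\begin{rem}\label{rem:limits}
The manifold $K3\#\CP^2$ is diffeomorphic to $4\CP^2\# 19\overline{\CP}{}^2$ \cite{Moishezon}. Hence the two manifolds in Theorem~\ref{thm:main} both become $N\# 23\CP^2$ after a single connected sum with $\CP^2$.

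Theorem~\ref{thm:orientable} does supply candidates for the orientable problem. The manifolds $M_0\# kK3$ and $M_1\# kK3$ are homeomorphic once $3k\ge\st(M_0,M_1)$, because $K3$ splits off $3S$ topologically. We do not know whether they become diffeomorphic after one stabilization.
\end{rem}

\end{document}
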